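\documentclass[10pt]{amsart}
\usepackage{amsfonts,amssymb,amsthm,amsmath}
\usepackage[margin=25mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{Ex}{Examples}
\newcommand{\F}{\mathbb F}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\ue}{\mathrm u}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\fsl}{\mathfrak{sl}}\newcommand{\fL}{\mathfrak L}
\newcommand{\cP}{\mathcal P}\newcommand{\cQ}{\mathcal Q}\newcommand{\cB}{\mathcal B}
\newcommand{\pr}{\mathrm{pr}}\newcommand{\St}{\mathrm{St}}\newcommand{\eps}{\epsilon}
\begin{document}
\title[Primitive ideals in positive characteristic]{Primitive ideals of $\ue(\fsl(\infty))$ and $\F S_\infty$ in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

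\begin{abstract}
Over an algebraically closed field $\F$ of any characteristic $p>0$, we classify the primitive ideals of the restricted enveloping algebra of $\fsl(\infty)$ and of the group algebra of the finitary symmetric group. The main new ingredient is a classification of the prime thick tensor ideals of tilting $\GL(n)$-modules, for all $n$ and $p$. It also gives a parametrization of the cells of tilting modules.
\end{abstract}
\maketitle

\section{Introduction}
The simple modules of a direct limit of finite groups, or of finite-dimensional Lie algebras, can rarely be classified. Their annihilators, the \emph{primitive ideals}, are more accessible, since they are governed by branching at the finite stages. A.~Zalesskii made this precise through the notion of an inductive system~\cite{Za}. In characteristic $0$ the two basic cases are settled. The ideals of the group algebra of the finitary symmetric group $S_\infty$ were described by E.~Formanek and J.~Lawrence~\cite{FL}. For $\mathrm U(\fsl(\infty))$, I.~Penkov and A.~Petukhov~\cite{PP}, building on work of A.~Zhilinskii~\cite{Zh}, showed that the nonzero primitive ideals are indexed by two nonnegative integers $x,y$ and two Young diagrams.

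In characteristic $p$ the branching multiplicities are unknown, and to our knowledge only special families of ideals have been classified. The maximal ideals of $\F S_\infty$ were found by A.~Baranov and A.~Kleshchev~\cite{BK} for $p>2$, and recently by K.~Coulembier~\cite{Co2} for $p=2$. Minimal inductive systems for special linear groups were studied in~\cite{BS}. Coulembier~\cite{Co1} related the problem for $S_\infty$ to thick tensor ideals of tilting modules, and obtained examples from the tensor categories of~\cite{BEO}. The classification of these thick ideals is a long-standing problem in its own right. V.~Ostrik~\cite{Os} solved its analogue for quantum groups, H.~H.~Andersen~\cite{An} studied the modular case, and P.~Achar, W.~Hardesty and S.~Riche~\cite{AHR} conjectured a description by iterated nilpotent orbits; see also~\cite{AH}.

In this paper we classify the prime thick ideals for $\GL(n)$, with no restriction on $p$. We deduce complete lists of the primitive ideals of $\F S_\infty$ and of the restricted enveloping algebra $\ue(\fsl(\infty))$. The two Young diagrams of~\cite{PP} survive in characteristic $p$, while the pair $(x,y)$ is replaced by a finite multiset of sequences of integers between $1$ and $p$. We do not determine the inclusion order on these ideals.

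The proof does not require the tilting characters to be known. We show that, after suitable specializations, certain tilting characters of $\GL(n)$ become the tilting characters of a product of general linear groups, and this gives a recursion. The use of the loop algebra here is modelled on Weyl modules and extremal weight modules~\cite{CP,BN}. Apart from standard facts on tilting modules, we rely on W.~Turner's formula for the decomposition numbers of RoCK blocks~\cite{Tu} and on a theorem of A.~Kemer~\cite{Ke}.

\section{Main results}\label{Smain}
Fix an algebraically closed field $\F$ of characteristic $p>0$. A finite nonincreasing sequence of integers is \emph{$p$-regular} if no $p$ of its terms are equal. Partitions are written without zeros, and $\lambda^T$ is the transpose of $\lambda$.

A \emph{string} is a sequence $a=(a_0,a_1,\dots)$ of integers $1\le a_k\le p$, almost all equal to $1$. We omit the final $1$'s, and write $(1)$ for the constant string. A \emph{datum} is a finite, possibly empty, multiset $X$ of strings. Its \emph{size} is $|X|:=\sum_{a\in X}\prod_k a_k$. We call $X$ \emph{restricted} if $a_0<p$ for all $a\in X$. For $1\le r\le p$, let $X_r$ be the datum formed by the strings $(a_1,a_2,\dots)$, where $a\in X$ and $a_0=r$. Let $\pi(X)$ be the partition of $|X|$ with $|X_r|$ parts equal to $r$.

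We attach to $X$ a set of weights. The \emph{beads} of a dominant weight $\lambda$ of $\GL(n)$ are the integers $\lambda_i+n-i$. Let $\pi$ be a partition of $n$ with $m_r$ parts equal to $r$ and no part exceeding $p$. We list its parts in increasing order, $\pi_1\le\dots\le\pi_q$, and put
$$Z_\pi:=\GL(m_1)\times\dots\times\GL(m_p).$$
A dominant weight of $Z_\pi$ is written as $\nu=(\nu_1,\dots,\nu_q)=(\nu^{(1)},\dots,\nu^{(p)})$. Put $b_r(rk+i):=pk+p-r+i$ for $k\in\Z$, $0\le i<r$, and
$$B_j:=\{b_{\pi_j}(\pi_j(q-j)+\nu_j+i)\mid 0\le i<\pi_j\}.$$
We call $\nu$ \emph{separated} if all elements of $B_j$ exceed all elements of $B_{j+1}$, for every $j$. In this case $\lambda(\pi,\nu)$ denotes the weight of $\GL(n)$ with beads $\bigcup B_j$. The condition is automatic when $\pi_j=\pi_{j+1}$, so every dominant $\nu$ becomes separated after adding multiples of the determinants of the factors of $Z_\pi$.

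If all strings of $X$ equal $(1)$, let $\Omega(X)$ be the set of all dominant weights of $\GL(|X|)$. Otherwise define recursively
$$\Omega(X):=\{\lambda(\pi(X),\nu)+(k,\dots,k)\mid k\in\Z,\ \nu\text{ is separated},\ \nu^{(r)}\in\Omega(X_r)\text{ for all }r\}.$$

Let $\ue_N$ be the restricted enveloping algebra of $\fsl(N)$, so that $\ue(\fsl(\infty))=\bigcup\ue_N$. For a partition $\lambda$ with parts at most $N$, let $L_N[\lambda]$ be the simple $\GL(N)$-module with highest weight $\lambda^T$. The simple $\ue_N$-modules are the $L_N[\lambda]$ with $\lambda$ $p$-regular and $\lambda_1<N$. The simple $\F S_N$-modules are the $D^\lambda$, for $p$-regular partitions $\lambda$ of $N$. If $A=\bigcup A_N$ is one of our two algebras and $I\subset A$ is an ideal, then $\Phi(I)$ denotes the set of simple $A_N$-modules annihilated by $I\cap A_N$, for all $N$.

Let $Y=(l_1,\dots,l_s)$ and $Y'=(l'_1,\dots,l'_{s'})$ be $p$-regular partitions, possibly empty. Consider all $N$ and all $p$-regular partitions with parts less than $N$ of the form
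\begin{equation}\label{Eshape}
\lambda=(N-l'_{s'},\dots,N-l'_1,\ \mu,\ l_1,\dots,l_s)
\end{equation}
with $\mu\in\Omega(X)$. Let $\Phi(X,Y,Y')$ be the set of composition factors of the restrictions of these modules $L_N[\lambda]$ to the algebras $\ue_M$, $M\le N$. Similarly, let $\Phi(X,Y)$ be the set of composition factors of the restrictions of the modules $D^\lambda$, where $\lambda=(\mu,l_1,\dots,l_s)$ is a $p$-regular partition and $\mu\in\Omega(X)$.

\begin{theorem}\label{T1}
For each restricted datum $X$ and each pair of $p$-regular partitions $Y,Y'$ there is a unique primitive ideal $I(X,Y,Y')$ of $\ue(\fsl(\infty))$ with $\Phi(I(X,Y,Y'))=\Phi(X,Y,Y')$. These ideals are nonzero and pairwise distinct. Together with $0$ they are all the primitive ideals of $\ue(\fsl(\infty))$.
\end{theorem}

\begin{theorem}\label{T2}
For each nonempty restricted datum $X$ and each $p$-regular partition $Y$ there is a unique primitive ideal $J(X,Y)$ of $\F S_\infty$ with $\Phi(J(X,Y))=\Phi(X,Y)$. These ideals are nonzero and pairwise distinct. Together with $0$ they are all the primitive ideals of $\F S_\infty$.
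\end{theorem}

Both results come from a theorem about $\GL(n)$. Let $T(\lambda)$ be the indecomposable tilting module with highest weight $\lambda$. We write $T\mid K$ if $T$ is isomorphic to a direct summand of $K$. For indecomposable tilting modules we write $T'\le T$ if $T'\mid T\otimes K$ for some tilting module $K$. The modules are \emph{equivalent} if $T'\le T\le T'$, and the equivalence classes are the \emph{cells}. A \emph{thick ideal} is a class of tilting modules closed under finite direct sums, direct summands and tensoring with tilting modules. It is \emph{prime} if it is proper and contains $K\otimes K'$ only when it contains $K$ or $K'$. Put
$$\cP(X):=\{T(\lambda)\mid T(\mu)\le T(\lambda)\text{ for some }\mu\in\Omega(X)\}.$$

\begin{theorem}\label{T3}
For all $n$ and $p$, the prime thick ideals of tilting $\GL(n)$-modules are in bijection with the data $X$ of size $n$. The ideal attached to $X$ consists of the modules with no summand in $\cP(X)$.
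\end{theorem}

\section{Corollaries and examples}
A \emph{filter} is a nonempty set of indecomposable tilting modules which is upward closed for $\le$, and in which any two elements have a common lower bound. Since $T\mid T\otimes T^*\otimes T$, the filters are exactly the complements of the prime thick ideals. Thus Theorem~\ref{T3} says that $X\mapsto\cP(X)$ is a bijection onto the set of filters.

\begin{corollary}
a) The cells of tilting $\GL(n)$-modules are in bijection with the data of size $n$ without repeated strings.

b) Every proper thick ideal is an intersection of finitely many of the ideals of Theorem~\ref{T3}.
\end{corollary}
\begin{proof}
a) Cells correspond to filters having a least element. By the recursion~\eqref{Erec} below, $\cP(X)$ has a least element iff every $\cP(X_r)$ has one. So we may assume that $X$ consists of $k$ copies of $(1)$, and then $\cP(X)$ contains all indecomposable tilting $\GL(k)$-modules. For $k\le1$ there is a least one. For $k\ge2$ a least one would be projective over all Frobenius kernels of $\SL(k)$, which is impossible in finite dimension.

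b) We have $T(\lambda+\mu)\le T(\lambda)$ for dominant $\lambda,\mu$. Hence thick ideals satisfy the ascending chain condition, by Dickson's lemma. It remains to note that a proper thick ideal which is not prime is the intersection of two larger ones.
\end{proof}

\begin{Ex}
Let $X=\{(a)\}$ with $a<p$. Then $\cP(X)$ consists of the $T(\lambda)$ with $\lambda_1-\lambda_a\le p-a$. The set $\Phi(X,\emptyset,\emptyset)$ consists of the exterior powers of the natural modules if $a=1$, and of their truncated symmetric powers if $a=p-1$. So the integers $x,y$ of~\cite{PP} correspond to the multiplicities of the strings $(p-1)$ and $(1)$. For $p>2$ the ideals $J(\{(a)\},\emptyset)$ are the maximal ideals of~\cite{BK}.

If $p=2$ and $X=\{(1,2)\}$, then $\Omega(X)=\{(j+1,j)\mid j\in\Z\}$. The ideal $J(X,\emptyset)$ is the second maximal ideal of~\cite{Co2}.

The data of size $2$ are $\{(1),(1)\}$ and $\{(2)\},\{(1,2)\},\{(1,1,2)\},\dots$. They give the zero ideal and the familiar chain of ideals generated by the modules $T(p^k-1,0)$, $k\ge1$.\hfill$\diamondsuit$
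\end{Ex}

\section{Proof of Theorem~\ref{T3}}\label{S4}
We first reduce the theorem to Proposition~\ref{Pcell}. That statement is then derived from a character formula, Proposition~\ref{Pkey}.

Let $R$ be the complexified character ring of $\GL(n)$, with Weyl characters $s_\lambda$ and tilting characters $t_\lambda=\operatorname{ch}T(\lambda)$. Let $V$ be the natural module. We say that the bead $pk+p-r$, where $1\le r\le p$, lies on \emph{runner} $r$ at \emph{level} $k$. The \emph{content} of $\lambda$, or of $T(\lambda)$, is the $p$-tuple of the numbers of beads on the runners. Arranging it in decreasing order gives the \emph{sorted content}. Sorted contents are compared by dominance. For $\pi$ as in Section~\ref{Smain}, let $c(\pi)$ be the content with $c_r=\#\{j\mid\pi_j\ge r\}$. Every sorted content has this form.

We use the following standard facts; see \cite{Do,Ma} and~\cite[Chapters II.6 and II.E]{Ja}.
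\begin{itemize}
\item[(F1)] Duals, tensor products, and restrictions to Levi subgroups of tilting modules are tilting. Let $\xi$ be a dominant cocharacter with centralizer $L$. Then the part of $t_\lambda$ of highest $\xi$-degree is the character of the indecomposable tilting $L$-module with highest weight $\lambda$.
\item[(F2)] The category of rational modules is a direct sum over contents $d$, by the linkage principle. We write $\pr_d$ for the projections, and $R=\bigoplus R_d$.
\item[(F3)] For a partition $\lambda$ we have $T(\lambda)\mid\bigotimes_i\Lambda^{\lambda^T_i}V$. The character $t_\lambda$ is the specialization of a symmetric function independent of $n$, which specializes to $0$ if $\lambda$ has more than $n$ parts. These symmetric functions are dual, for the Hall form, to the functions $\omega(\operatorname{ch}L[\lambda])$. Here $\omega$ is the standard involution, and $L[\lambda]=L_N[\lambda]$ for large $N$.
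\item[(F4)] If the partition $\lambda$ is $p$-regular, then $t_\lambda=\sum_\mu[S^\mu:D^\lambda]\,s_\mu$, where $S^\mu$ is the Specht module, and $T(\lambda)\mid V^{\otimes|\lambda|}$.
\end{itemize}

\subsection{The recursion}
\begin{lemma}\label{Ladj}
Let $T'\le T$. Then

a) $T'\mid T\otimes T''$ for some indecomposable summand $T''$ of $T^*\otimes T'$;

b) $T'$ is equivalent to a module with the same content as $T$.
\end{lemma}
\begin{proof}
Let $T'\mid T\otimes K$, and let $d$ be the content of $T$. Let $G$ be one of the functors $T\otimes(-)$ and $K\otimes\pr_d(-)$. Its right adjoint $G^*$ is $T^*\otimes(-)$ or $\pr_d(K^*\otimes-)$, respectively. There is a split surjection onto $T'$ from $G(K)$, respectively from $G(T)$, and it factors through the counit $GG^*T'\to T'$. Hence $T'\mid G(T'')$ for an indecomposable summand $T''$ of $G^*T'$. The two choices of $G$ give a) and b).
\end{proof}

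\begin{proposition}\label{Pcell}
For each $\pi$ there are indecomposable tilting modules $T^\pi_\nu$ of content $c(\pi)$, indexed by the dominant weights $\nu$ of $Z_\pi$, with the following properties.

a) If $\nu$ is separated, then $T^\pi_\nu=T(\lambda(\pi,\nu))$.

b) $T^\pi_{\nu'}\le T^\pi_\nu$ iff $T(\nu')\le T(\nu)$ as $Z_\pi$-modules.

c) If $T\ge T^\pi_\nu$, then the sorted content of $T$ is dominated by $c(\pi)$.

d) An indecomposable tilting module of sorted content $c(\pi)$ is equivalent either to some $T^\pi_\nu$, or to a module whose sorted content strictly dominates $c(\pi)$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{T3}]
Let $\cP$ be a filter. Choose $\pi$ so that $c(\pi)$ is maximal among the sorted contents occurring in $\cP$. By d), the set $\cQ=\{T(\nu)\mid T^\pi_\nu\in\cP\}$ is nonempty. Given $T_1,T_2\in\cP$, choose $T\in\cP$ below $T_1$, $T_2$ and some $T^\pi_\nu\in\cP$. By Lemma~\ref{Ladj}b), $T$ is equivalent to a module of content $c(\pi)$. By d) and maximality, it is equivalent to some $T^\pi_{\nu'}$. Hence $\cP$ is the upward closure of $\{T^\pi_\nu\mid T(\nu)\in\cQ\}$, and $\cQ$ is a filter for $Z_\pi$ by b).

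Conversely, for any $\pi$ and any filter $\cQ$ for $Z_\pi$, this upward closure is a filter. It determines $\pi$ by c), and $\cQ$ by b). The preorder for $Z_\pi$ is the product of the preorders for its factors, so $\cQ$ is a product of filters $\cQ_r$ for the groups $\GL(m_r)$. We obtain a bijection
\begin{equation}\label{Erec}
\cP\longleftrightarrow(\pi;\cQ_1,\dots,\cQ_p).
\end{equation}
The filter of all indecomposable modules corresponds to $\pi=(1^n)$ with $\cQ_1$ the same filter. By a), by b), and by induction on the lengths of the strings, $\cP(X)$ is the filter corresponding to $(\pi(X);\cP(X_1),\dots,\cP(X_p))$. The same induction shows that $\cP(X)$ determines $X$.

It remains to see that every filter has the form $\cP(X)$. We use induction on $n$. If $\pi\ne(1^n)$, then all $m_r<n$, and we are done. So the only remaining case is that iterating~\eqref{Erec} gives $\pi=(1^n)$ forever. Put $\rho=(n-1,\dots,1,0)$. Up to a power of the determinant, $\lambda((1^n),\nu)=(p-1)\rho+p\nu$. Every filter contains the trivial module, so $\cP$ contains $T((p^k-1)\rho)$ for all $k$. For any $\lambda$ and large $k$ the weight $(p^k-1)\rho-\lambda$ is dominant, whence $T((p^k-1)\rho)\le T(\lambda)$. Thus $\cP=\cP(X)$, where $X$ consists of $n$ copies of $(1)$.
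\end{proof}

\subsection{Specialization of characters}
From now on $\pi$ is fixed, $c=c(\pi)$ and $Z=Z_\pi$.

Let $H$ have basis $\mathbf e_b$, $b\in\Z$. Identify $R$ with $\Lambda^nH$ by sending $s_\lambda$ to the wedge of its beads in decreasing order. Writing $\mathbf e_{pk+p-r}=z^kv_r$, we identify $H$ with $\C^p[z^{\pm1}]$. Then the Lie algebra $\fL=\mathfrak{gl}_p(\C[z^{\pm1}])$ acts on $R$, and the $R_d$ are its weight spaces. The element $z^k\eps_{rr'}$ moves one bead from runner $r'$ to runner $r$ and raises its level by $k$.

Multiplication by the power sum of degree $j\in\Z$ acts as the element $\mathbf e_b\mapsto\mathbf e_{b+j}$ of $\fL$. Each $z^k\eps_{rr'}$ with $r\ne r'$ is a weight component of such an element. These components and the power sums generate $\fL$. Therefore
\begin{equation}\label{Esub}
\text{\emph{every ideal of $R$ spanned by tilting characters is an $\fL$-submodule.}}
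\end{equation}

Let $\zeta$ be the primitive $2p$-th root of unity with the smallest positive argument. For $f\in R$, let $\psi(f)=\psi_\pi(f)\in\C[y_1^{\pm1},\dots,y_q^{\pm1}]$ be the value of $f$ at the eigenvalues
$$y_j\zeta^{\pi_j+1-2i},\qquad 1\le j\le q,\quad 1\le i\le\pi_j.$$

\begin{lemma}\label{Lpos}
All coefficients of $\psi(t_\lambda)$ are nonnegative. Hence the $t_\lambda$ with $\psi(t_\lambda)=0$ span an ideal $I_\pi$ of $R$.
\end{lemma}
\begin{proof}
By (F1) we may assume that $\pi$ has a single part $r\le p$. Map $\SL(2)$ to $\GL(r)$ by its tilting module $\mathrm S^{r-1}(\F^2)$. Each $\Lambda^kV$ is a summand of $V^{\otimes k}$ or is the determinant. So, by (F3), tilting modules restrict to tilting $\SL(2)$-modules. At $\operatorname{diag}(\zeta,\zeta^{-1})$, the indecomposable tilting character of $\SL(2)$ with highest weight $k$ is positive if $k<p-1$. Otherwise it is divisible by the Steinberg character, and so it vanishes.
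\end{proof}

Put $w_j=y_j^p$ and $u_j=(-1)^{\pi_j-1}w_j$. Thus $u_j$ is the $p$-th power of each eigenvalue in the $j$-th block. Let $w^{(r)}$ be the set of those $w_j$ with $\pi_j=r$. We regard the character ring $R(Z)$ as the ring of Laurent polynomials symmetric in each $w^{(r)}$. Let
$$W=\C[u_1^{\pm1},\dots,u_q^{\pm1}]\otimes\Lambda^{\pi_1}\C^p\otimes\dots\otimes\Lambda^{\pi_q}\C^p,$$
where $\fL$ acts on the $j$-th exterior power through $z\mapsto u_j$. The map $z^kv_r\mapsto(u_j^kv_r)_j$ induces an $\fL$-homomorphism $\Psi:R\to W$. All sorted contents of $W$ are dominated by $c$, and $W_c$ is free of rank one over $\C[u^{\pm1}]$.

Apply Laplace expansion to the numerator of Weyl's formula for $\psi(s_\lambda)$. It expresses this numerator as the image of $\Psi(s_\lambda)$ under a fixed $\C[u^{\pm1}]$-linear map $W\to\C[y^{\pm1}]$. The values of this map on the standard basis of $W$ are products of Vandermonde determinants. They are nonzero, and so is Weyl's denominator, because $\pi_j\le p$. This has two consequences. First,
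\begin{equation}\label{Edom}
\psi(R_d)=0\quad\text{unless the sorted content $d$ is dominated by $c$.}
\end{equation}
Second, let $\kappa=\lambda(\pi,0)$. This is the $p$-core whose beads on runner $r$ fill the levels $0,\dots,c_r-1$, so $t_\kappa=s_\kappa$. Put $D=\psi(s_\kappa)\ne0$. Then for $f\in R_c$ we have $\psi(f)=D\,f^\flat$ with $f^\flat\in R(Z)$, and
\begin{equation}\label{Eflat}
s_\lambda^\flat=\pm\prod_{r=1}^p s_{\lambda^{[r]}}(U_r),\qquad U_r=\{u_j\mid\pi_j\ge r\}.
\end{equation}
Here $\lambda^{[r]}$ is the weight of $\GL(c_r)$ whose beads are the levels occupied on runner $r$. The sign is $+$ for $\kappa$. It is multiplied by $(-1)^h$ whenever a bead moves by one level and jumps over $h$ beads.

By Lemma~\ref{Lpos}, $D$ and all nonzero $t_\lambda^\flat$ take positive values at positive $y$. Let $c+\alpha_r$ denote the content obtained from $c$ by moving a bead from runner $r+1$ to runner $r$.

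\begin{lemma}\label{Lker}
The map $\flat:R_c\to R(Z)$ is surjective. Its kernel is
$$N:=\sum_{r<p}\ \sum_{k\in\Z}z^k\eps_{r+1,r}R_{c+\alpha_r},$$
and $N=I_\pi\cap R_c$. Consequently the nonzero $t_\lambda^\flat$, with $\lambda$ of content $c$, are distinct and form a basis $\cB$ of $R(Z)$.
\end{lemma}
\begin{proof}
Identify $R_c=\bigotimes_r\Lambda^{c_r}\C[z^{\pm1}]$ with $\Delta S$. Here $S$ is the ring of Laurent polynomials symmetric in each of $p$ alphabets $A_r$ of sizes $c_r$, and $\Delta$ is the product of their Vandermonde determinants. Then $\flat$ becomes the surjective ring homomorphism $A_r\mapsto U_r$. The operators $z^k\eps_{rr}$ multiply by the power sums of $A_r$, and they preserve $N$. Hence $N=\Delta\mathfrak n$ for an ideal $\mathfrak n\subset S$.

Put $\Pi_r(\tau)=\prod_{a\in A_r}(\tau-a)$. Applying $z^k\eps_{r+1,r}$ to the product of Vandermonde determinants in $R_{c+\alpha_r}$ gives
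$$\pm\Delta\sum_{a\in A_{r+1}}a^k\,\Pi_r(a)/\Pi_{r+1}'(a).$$
For $k\ge0$ these sums are the coefficients of the negative powers of $\tau$ in $\Pi_r/\Pi_{r+1}$. So $\Pi_{r+1}$ divides $\Pi_r$ modulo $\mathfrak n$. Therefore $S/\mathfrak n$ is generated by the coefficients of the monic polynomials $\Pi_r/\Pi_{r+1}$ and $\Pi_p$, of degrees $m_r$ and $m_p$, and by the inverses of their constant terms. Their images under $\flat$ are the standard generators of the localized polynomial ring $R(Z)$.

By~\eqref{Edom} and~\eqref{Esub} we have $N\subset I_\pi\cap R_c\subset\ker\flat$. So $\flat$ induces a map $S/\mathfrak n\to R(Z)$, and by the previous paragraph it is an isomorphism.
\end{proof}

\begin{proposition}\label{Pkey}
The basis $\cB$ consists of the indecomposable tilting characters $t_\nu$ of $Z$. If $\nu$ is separated, then $t_{\lambda(\pi,\nu)}^\flat=t_\nu$.
\end{proposition}

\begin{proof}[Proof of Proposition~\ref{Pcell}]
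Let $T^\pi_\nu$ be the indecomposable module of content $c$ with $(\operatorname{ch}T^\pi_\nu)^\flat=t_\nu$. Then a) holds, and c) follows from Lemma~\ref{Lpos} and~\eqref{Edom}.

For d), note that by Lemma~\ref{Ladj}b) the modules equivalent to one of content $d$ span an ideal $J_d\supset R_d$. It is an $\fL$-submodule by~\eqref{Esub}, so it contains $R_{d'}$ for every rearrangement $d'$ of $d$. We may therefore assume that our module $T$ has content $c$. If $\psi(\operatorname{ch}T)\ne0$, then $T$ is some $T^\pi_\nu$. Otherwise $\operatorname{ch}T\in N\subset\sum_rJ_{c+\alpha_r}$, and $T$ is equivalent to a module of content $c+\alpha_r$ for some $r$.

For b), consider the span of the characters of the modules $T\le T^\pi_\nu$. By~\eqref{Esub} its intersection with $R_c$ is an $S$-submodule. So the $t_{\nu'}$ with $T^\pi_{\nu'}\le T^\pi_\nu$ span an ideal of $R(Z)$. This proves the ``if'' part.

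Conversely, let $K$ be a tilting $\GL(n)$-module. Since $\operatorname{ch}K$ is a polynomial in the power sums, it acts on $R$ through the enveloping algebra of $\fL$. The same element acts $\C[u^{\pm1}]$-linearly on $W$. As $W_c$ has rank one, there is $g$ such that
$$\pr_c(f\cdot\operatorname{ch}K)^\flat=g\,f^\flat\qquad\text{for all }f\in R_c.$$
Taking $f=t_\kappa$ shows that $g$ is the character of a tilting $Z$-module. If $T^\pi_{\nu'}\mid T^\pi_\nu\otimes K$, then $t_{\nu'}$ occurs in $g\,t_\nu$. Hence $T(\nu')\le T(\nu)$.
\end{proof}

\subsection{Proof of Proposition~\ref{Pkey}: no part equals $p$}
For separated $\nu$ put $b^\pi_\nu:=t_{\lambda(\pi,\nu)}^\flat$. In particular $b_0^\pi=1$. The first lemma holds for every $\pi$.

\begin{lemma}\label{Llevi}
Let $\nu$ be separated, and let $\xi_1\ge\dots\ge\xi_q$ be integers. Give $w_j$ degree $\xi_j$, and let $E$ run over the maximal intervals of $\{1,\dots,q\}$ on which $\xi$ is constant. Then the part of highest degree of $b^\pi_\nu$ is $\prod_Eb^{\pi|E}_{\nu|E}$. In particular it is $w^\nu$ if $\xi$ is strictly decreasing, and $b^\pi_\nu\in\cB$.
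\end{lemma}
\begin{proof}
If $\pi$ has a single part, then any two beads of $\lambda=\lambda(\pi,\nu)$ differ by less than $p$, so $t_\lambda=s_\lambda$. By~\eqref{Eflat} and positivity, $b^\pi_\nu=w^\nu$.

In general, the entries of $\lambda(\pi,\nu)$ belonging to an interval $E$ form the weight $\lambda(\pi|E,\nu|E)$, shifted by a constant which does not depend on $\nu$. By (F1), the part of highest degree of $\psi(t_{\lambda(\pi,\nu)})$ is the product of the specializations of the corresponding tilting characters, provided this product is nonzero. For strictly decreasing $\xi$ it is nonzero by the first paragraph. So every $b^\pi_\nu$ is nonzero, and hence the product is nonzero for all $\xi$. Dividing by the same identity for $\nu=0$ proves the lemma.
\end{proof}

\begin{lemma}\label{Lop}
Let $r<p$ and $1\le k\le m_r$. Multiplication by the $k$-th elementary symmetric function of $w^{(r)}$, or of the inverses of these variables, has nonnegative integer matrix entries in the basis $\cB$.
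\end{lemma}
\begin{proof}
We work in the $\fL$-module $M=R/I_\pi$. Call an operator \emph{positive} if it has nonnegative integer entries in the basis of tilting characters. The operators $\eps_{i,i+1}$, $\eps_{i+1,i}$, $z\eps_{p,1}$ and $z^{-1}\eps_{1,p}$ are components of tensoring with $V$ or $V^*$. Their divided powers are integral on Weyl characters. So these divided powers are positive.

Let $\sigma_i\in\SL(p,\C)$ exchange $v_i$ and $v_{i+1}$ up to sign. Let $d$ be a content with $d_i\ge d_{i+1}$ and $M_{d+\alpha_i}=0$. By $\fsl(2)$-theory, $\sigma_i$ acts on $M_d$ as $\pm$ a divided power of $\eps_{i+1,i}$, and its inverse acts as $\pm$ a divided power of $\eps_{i,i+1}$. So both are positive up to sign.

Start from the content $c$, or from the content obtained from it by moving $k$ beads from runner $r$ to runner $r+1$. By adjacent transpositions, carry runner $r$ to position $1$ and runner $r+1$ to position $p$. We claim that each step is positive up to sign, in both directions. When runner $r$ passes a runner $i<r$, the latter has at least as many beads. Moving one more bead to it would leave more than $c_1+\dots+c_{r-1}$ beads on $r-1$ runners. When runner $r+1$ passes a runner $i>r+1$, the latter has at most as many beads. Moving a bead from it would leave more than $c_1+\dots+c_{r+1}$ beads on $r+1$ runners. In both cases the resulting content does not occur in $M$, by~\eqref{Edom}. This proves the claim.

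Conjugation by this permutation turns $z\eps_{r+1,r}$ into $\pm z\eps_{p,1}$, and $z^{-1}\eps_{r,r+1}$ into $\pm z^{-1}\eps_{1,p}$. Hence the operators
$$\frac1{k!^2}\,\eps_{r,r+1}^k(z\eps_{r+1,r})^k,\qquad \frac1{k!^2}\,(z^{-1}\eps_{r,r+1})^k\eps_{r+1,r}^k$$
on $M_c$ are positive up to sign. On $W_c$ only the tensor factors with $\pi_j=r$ contribute to them. They act there as the $k$-th elementary symmetric functions of these $u_j$ and of these $u_j^{-1}$, respectively. The signs are as asserted, because $1\in\cB$ and all elements of $\cB$ are positive at positive $w$.
\end{proof}

Assume for the rest of this subsection that $m_p=0$.

\begin{lemma}\label{Lprod}
For dominant $\nu$ of $\GL(m)$ put $b^{r,m}_\nu:=b^{(r^m)}_\nu$. Then $\cB$ consists of the products $\prod_rb^{r,m_r}_{\nu^{(r)}}(w^{(r)})$, where $\nu$ runs over all dominant weights of $Z$. Moreover, $b^{r,m}_{\nu+(1,\dots,1)}=w_1\cdots w_m\,b^{r,m}_\nu$.
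\end{lemma}
\begin{proof}
By Lemma~\ref{Lop}, every monomial $g$ in the elementary symmetric functions and the inverse determinants is a nonnegative combination of $\cB$. These monomials span $R(Z)$, so each $b\in\cB$ occurs in some $g$. By Lemma~\ref{Lpos}, every monomial in $y$ occurring in $Db$ then occurs in $Dg$. Compare the highest and the lowest degrees in each group of variables. Since $g$ is homogeneous in each $w^{(r)}$, so is $b$.

By Lemma~\ref{Lop} again, multiplication by the determinant of a factor of $Z$ permutes $\cB$.

Now take $\pi=(r^m)$. By Lemma~\ref{Llevi}, $b^{r,m}_\nu$ equals $w^\nu$ plus monomials which are lower in the dominance order. Hence these elements span $R(\GL(m))$, and they form the whole basis $\cB$. Comparing leading terms gives the last assertion.

For general $\pi$ and separated $\nu$, apply Lemma~\ref{Llevi} with the intervals on which $\pi_j$ is constant. By homogeneity, $b^\pi_\nu$ equals the stated product. Multiplying by determinants, we find that all the stated products lie in $\cB$. They span $R(Z)$, so they exhaust $\cB$.
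\end{proof}

It remains to prove that $b^{r,m}_\nu=t_\nu$. We use the following theorem of Turner~\cite[Theorem~132]{Tu}. It is the modular version of the formula of~\cite{CT,LM}; see also~\cite{EK,KM}. Let $f\mapsto f(x|x')$ be the linear map on symmetric functions given by
$$s_\gamma(x|x')=\sum_{\alpha,\beta}c^\gamma_{\alpha\beta}\,s_\alpha(x)s_{\beta^T}(x'),$$
where the $c^\gamma_{\alpha\beta}$ are the Littlewood--Richardson coefficients.

\begin{theorem}[Turner]\label{Tturner}
Consider a block of weight $d$ of a symmetric group, whose core has at least $d-1$ more beads on runner $r$ than on runner $r+1$, for all $r<p$. Write $(\mu^{[1]},\dots,\mu^{[p]})$ for the $p$-quotient of a partition $\mu$ in this block. Then $\lambda$ is $p$-regular iff $\lambda^{[p]}=\emptyset$, and in that case
$$\sum_\mu[S^\mu:D^\lambda]\prod_{r=1}^ps_{\mu^{[r]}}(x^{(r)})=\prod_{r=1}^{p-1}t_{\lambda^{[r]}}(x^{(r)}|x^{(r+1)}),$$
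where $x^{(1)},\dots,x^{(p)}$ are independent alphabets.
\end{theorem}

By Lemma~\ref{Lprod} we may assume that $\nu$ has nonnegative entries, with sum $d$. Choose $m'\ge\max(m,2d)$, and take $\pi$ with $m_1=\dots=m_{p-1}=m'$ and $m_p=0$. Theorem~\ref{Tturner} applies to the block of weight $d$ with core $\kappa$. In this block, a bead which moves by one level on runner $i$ jumps over exactly $i-1$ beads. So~\eqref{Eflat} reads
$$s_\mu^\flat=\prod_is_{\mu^{[i]}}\bigl((-1)^{i-1}U_i\bigr).$$
Let $\lambda$ have $\lambda^{[r]}=\nu$, with the other components of its $p$-quotient empty. By (F4) and Theorem~\ref{Tturner},
$$t_\lambda^\flat=t_\nu\bigl((-1)^{r-1}U_r\,\big|\,(-1)^rU_{r+1}\bigr)=t_\nu(w^{(r)}).$$
The second equality is the usual cancellation property of the functions $s_\gamma(x|x')$.

Thus $t_\nu(w^{(r)})\in\cB$. By Lemma~\ref{Lprod} and comparison of leading terms, $b^{r,m'}_{\nu'}=t_{\nu'}$, where $\nu'$ is $\nu$ padded with zeros. Take the parts of highest degree for the splitting $m'=m+(m'-m)$. By Lemma~\ref{Llevi} and (F1) we get $b^{r,m}_\nu=t_\nu$. This proves Proposition~\ref{Pkey} when $m_p=0$.

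\subsection{Proof of Proposition~\ref{Pkey}: the general case}
The eigenvalues $g_i$ of a block of size $p$ satisfy $\prod_i(1+\tau g_i)=1+\tau^pw_j$. So evaluation at such blocks sends the elementary symmetric function $e_{pk}$ to $e_k(w^{(p)})$, and the other $e_k$ to $0$. After conjugation by $\omega$, this map is adjoint to the Frobenius twist $f(x)\mapsto f(x^p)$.

Let $\pi^\circ$ be $\pi$ with its parts equal to $p$ removed. By (F3), for every partition $\lambda$,
\begin{equation}\label{Est}
\psi_\pi(t_\lambda)=\sum_{\alpha,\beta}\,[L[\alpha]\otimes L[\beta]^{(1)}:L[\lambda]]\ \psi_{\pi^\circ}(t_\alpha)\,t_\beta(w^{(p)}).
\end{equation}
Let $\alpha\cup\beta^p$ be the partition consisting of the parts of $\alpha$ and $p$ copies of each part of $\beta$. We use two consequences of Steinberg's tensor product theorem. If $\alpha$ is $p$-regular, the multiplicity in~\eqref{Est} is $1$ for $\lambda=\alpha\cup\beta^p$ and $0$ otherwise. If $\lambda$ is $p$-regular, the only term is $\alpha=\lambda$, $\beta=\emptyset$.

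\begin{lemma}\label{Lreg}
Let $n\ge p$. A dominant weight $\lambda$ of $\GL(n)$ is $p$-regular iff $\psi_{(1,\dots,1,p)}(t_\lambda)=0$. Hence, for every $n$, the modules with $p$-regular highest weights are closed downward for $\le$.
\end{lemma}
\begin{proof}
Twisting by the determinant, we may assume that $\lambda$ has $n$ positive entries. If $\lambda$ is $p$-regular, then~\eqref{Est} gives $t_\lambda$ in $n-p$ variables, which is $0$. Otherwise apply (F1) to the Levi subgroup having a single block $\GL(p)$, placed at $p$ equal entries of $\lambda$. The resulting part of highest degree has nonzero specialization.
\end{proof}

Let $m=m_p>0$, and let $\nu=(\nu^\circ,\beta)$ be a dominant weight of $Z$, with $\beta=\nu^{(p)}$. By the previous subsection there is a weight $\alpha$ of $\GL(n-pm)$, of content $c(\pi^\circ)$, with $t_\alpha^\flat=t_{\nu^\circ}$. Twisting by $\det^p$ permutes $\cB$ and multiplies its elements by $\prod_jw_j^{\pi_j}$; the same holds for $\pi^\circ$. So, in proving that $t_\nu\in\cB$, we may assume that all entries of $\alpha$ and $\beta$ are positive.

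The weight $\alpha$ has an empty runner, so it is $p$-regular. The partition $\lambda=\alpha\cup\beta^p$ has $n$ parts and content $c$. Suppose that~\eqref{Est} contains a nonzero term indexed by a partition $\tilde\alpha$ which is not $p$-regular. By Lemmas~\ref{Lreg} and~\ref{Lpos} and formula~\eqref{Est}, we then have $\psi_{\pi'}(t_\lambda)\ne0$ for $\pi'=(1,\dots,1,p^{m+1})$. This contradicts~\eqref{Edom}, because $\lambda$ has only $m$ beads on runner $p$. Hence
$$\psi_\pi(t_\lambda)=\psi_{\pi^\circ}(t_\alpha)\,t_\beta(w^{(p)}).$$

The cores $\kappa$ for $\pi$ and for $\pi^\circ$ are the same $p$-regular partition. By~\eqref{Est}, they give the same polynomial $D$. So $t_\lambda^\flat=t_\nu$. Thus $\cB$ contains all the $t_\nu$, and therefore consists of them. Finally, for separated $\nu$ the element $b^\pi_\nu\in\cB$ has leading term $w^\nu$ by Lemma~\ref{Llevi}, so it equals $t_\nu$. This completes the proofs of Proposition~\ref{Pkey} and Theorem~\ref{T3}.\hfill$\square$

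\begin{corollary}\label{Crest}
The filter $\cP(X)$ contains a module with $p$-regular highest weight iff $X$ is restricted.
\end{corollary}
\begin{proof}
Let $\pi=\pi(X)$. If $X$ is restricted, then $T(\kappa)\in\cP(X)$, and $\kappa$ has an empty runner. Otherwise $\psi_\pi$ is a specialization of $\psi_{(1,\dots,1,p)}$. It does not vanish on the character of any element of $\cP(X)$, so Lemma~\ref{Lreg} applies.
\end{proof}

\section{Proof of Theorems~\ref{T1} and~\ref{T2}}
We describe primitive ideals by chains of simple modules, dispose of the unbounded chains, and classify the bounded ones by means of Theorem~\ref{T3}.

\subsection{Chains}
Let $A=\bigcup A_N$ be one of our two algebras. We say that a simple $A_M$-module \emph{occurs} in an $A_N$-module, $N\ge M$, if it is a composition factor of the restriction. A \emph{chain} is a sequence of simple $A_{N_k}$-modules $D_k$, with $N_1<N_2<\dots$, in which each $D_k$ occurs in $D_{k+1}$. Its \emph{closure} is the set of simple modules occurring in some $D_k$. The following lemma is a form of Zalesskii's correspondence~\cite{Za}.

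\begin{lemma}\label{Lchain}
The map $I\mapsto\Phi(I)$ is a bijection from the primitive ideals of $A$ onto the closures of chains.
\end{lemma}
\begin{proof}
A simple $A_N$-module lies in $\Phi(I)$ iff the corresponding primitive idempotent is not in $I$. Let $I$ be primitive, and let $e,e'\notin I$ be two such idempotents. Some element $eae'b$ fixes a nonzero vector of a simple module with annihilator $I$, so it is not nilpotent modulo $I$. Hence, for all large $N$, it acts nontrivially on some simple $A_N$-module in $\Phi(I)$. Thus any two members of $\Phi(I)$ occur in a third. Since $\Phi(I)$ is countable, it is the closure of a chain.

Conversely, given a chain, choose primitive idempotents $e_k\in A_{N_k}$ with $e_kD_k\ne0$ and $e_{k+1}\in e_kAe_k$. Let $I_0$ be the ideal of elements which annihilate almost all $D_k$. It contains no $e_k$, so the left ideal $I_0+\sum_kA(1-e_k)$ is proper. A maximal left ideal containing it defines a simple module which is annihilated by $I_0$ and by no $e_k$. The annihilator $I$ of this module has $\Phi(I)$ equal to the closure of the chain.

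Finally, if $I,I'$ are primitive and $\Phi(I)=\Phi(I')$, then every element of $I$ is nilpotent modulo $I'$. Hence $I\subset I'$, and by symmetry $I=I'$.
\end{proof}

Let $\lambda,\lambda'$ be partitions with at most $n$ parts, and put $\Lambda^\cdot V=\bigoplus_k\Lambda^kV$. The Hall form makes the product of symmetric functions adjoint to the coproduct. So (F3) and (F4) give the following branching criteria, in which the tilting modules are those of $\GL(n)$:
\begin{align}
L_N[\lambda]\text{ occurs in }L_{N'}[\lambda']\text{ over }\GL(N)&\iff T(\lambda')\mid T(\lambda)\otimes(\Lambda^\cdot V)^{\otimes(N'-N)},\label{Ebr1}\\
D^\lambda\text{ occurs in }D^{\lambda'}&\iff T(\lambda')\mid T(\lambda)\otimes V^{\otimes(|\lambda'|-|\lambda|)}.\label{Ebr2}
\end{align}

Let $\lambda_k$ be the $p$-regular partitions labelling a chain. The number of parts of $\lambda_k$ is nondecreasing in $k$. We call the chain \emph{bounded} if this number is eventually equal to some $n$.

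Over $\ue_N$, a module $L_N[\alpha]$ is a sum of copies of $L_N[\bar\alpha]$. Here $\bar\alpha$ is obtained from $\alpha$ by deleting the parts equal to $N$ and the groups of $p$ equal parts. Therefore, in a bounded chain for $\ue(\fsl(\infty))$, the module $L_{N_k}[\lambda_k]$ occurs in $L_{N_{k+1}}[\lambda_{k+1}]$ over $\GL(N_k)$ for all large $k$.

\subsection{Unbounded chains}
Kemer's theorem~\cite{Ke} states that every nonzero ideal of $\F S_\infty$ contains the antisymmetrizer $\sum_{g\in S_d}\operatorname{sgn}(g)g$ for some $d$.

\begin{lemma}\label{Lunb}
The closure of an unbounded chain consists of all simple modules. It corresponds to the zero ideal, which is primitive.
\end{lemma}
\begin{proof}
The antisymmetrizer of $S_d$ acts nontrivially on $D^\lambda$ whenever $\lambda$ has at least $d$ parts, since polytabloids have nonzero image in $D^\lambda$. Apply Kemer's theorem to the ideal generated by the idempotent of $D^\mu$. We find $n_0$ such that
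\begin{equation}\label{Ekemer}
D^\mu\text{ occurs in every $D^\lambda$ for which $\lambda$ has at least $n_0$ parts.}
\end{equation}
In particular unbounded chains exist for $\F S_\infty$, and their closure is everything. By Kemer's theorem once more, the corresponding primitive ideal is zero.

Now consider $\ue(\fsl(\infty))$. Fix $M$, and choose $n_0$ so that~\eqref{Ekemer} holds for all $\mu$ labelling simple $\ue_M$-modules. By~\eqref{Ebr1} and~\eqref{Ebr2}, it suffices to find in the closure a module $L_N[\lambda]$ such that $\lambda$ has at least $n_0$ parts and $N\ge M+|\lambda|$.

Let $\eta=(\eta_1,\dots,\eta_{N'})$ be the highest weight of a late member of the chain. Consecutive entries of $\eta$ differ by less than $p$, and $\eta_1-\eta_{N'}\ge2n_0$. Dualizing the chain if necessary, we may assume that $\eta_1-\eta_{\lfloor N'/2\rfloor}\ge n_0$ for infinitely many members.

Every subsequence of $\eta$ is the highest weight of a simple module occurring in the restriction. This follows from~\eqref{Ebr1}, from (F3), and from $T(\alpha+\beta)\mid T(\alpha)\otimes T(\beta)$. From the first half of $\eta$, select one entry of each value, starting with $\eta_1$ and stopping at the first value which is at most $\eta_1-n_0$. From the second half, select at least $N'/2p$ entries which are congruent modulo $p$. Reducing the consecutive differences of this subsequence modulo $p$, we obtain a module $L_N[\lambda]$ in the closure. Here $N\ge N'/2p$, the number of parts of $\lambda$ lies between $n_0$ and $n_0+2p$, and $\lambda_1\le n_0+1$. For large $N'$ this is the required module.

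The Steinberg modules $\St_N$ form an unbounded chain. Let $I$ be the corresponding primitive ideal. The module $\St_N$ is induced from the Steinberg module of the parabolic subalgebra with blocks of sizes $M$ and $N-M$. So its restriction to $\ue_M$ contains $(V_M^*)^{\otimes d}\otimes\St_M$ for all $d\le N-M$, where $V_M$ is the natural module. The sum of the $(V_M^*)^{\otimes d}$ is a faithful module over the Frobenius algebra $\ue_M$. Hence a finite multiple of it contains a nonzero free module, and the same is true after tensoring with $\St_M$. Thus $\St_N$ is faithful over $\ue_M$ for large $N$, and $I=0$.
\end{proof}

\subsection{Bounded chains}
\begin{proof}[Proof of Theorem~\ref{T1}]
By Lemmas~\ref{Lchain} and~\ref{Lunb}, the nonzero primitive ideals correspond to the closures of bounded chains. Consider such a chain $L_{N_k}[\lambda_k]$, in which all $\lambda_k$ have $n$ parts.

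\emph{Invariants of the chain.} By~\eqref{Ebr1}, for each $j$ both of the following are nondecreasing in $k$: the sum of the last $j$ parts of $\lambda_k$, and $jN_k$ minus the sum of its first $j$ parts. Each of these sequences therefore stabilizes or tends to infinity. So for large $k$ the partition $\lambda_k$ has the form~\eqref{Eshape}, with $N=N_k$ and with fixed $p$-regular partitions $Y,Y'$. Its middle part is a $p$-regular weight $\mu_k$ of some $\GL(m)$, and
\begin{equation}\label{Egrow}
(\mu_k)_m\to\infty,\qquad N_k-(\mu_k)_1\to\infty
\end{equation}
if $m>0$.

Let $\lambda,\lambda'$ be partitions of the form~\eqref{Eshape} with the same $Y,Y'$, with parameters $N\le N'$, and with middle parts $\mu,\mu'$. Apply (F1) to the cocharacter $(1^{s'},0^m,(-1)^s)$. The part of highest degree of $\Lambda^\cdot V$ is $\det\boxtimes\Lambda^\cdot V_m\boxtimes\mathbf 1$, where $V_m$ is the natural $\GL(m)$-module. Hence~\eqref{Ebr1} becomes
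\begin{equation}\label{Emid}
L_N[\lambda]\text{ occurs in }L_{N'}[\lambda']\text{ over }\GL(N)\iff T(\mu')\mid T(\mu)\otimes(\Lambda^\cdot V_m)^{\otimes(N'-N)}.
\end{equation}

In particular $T(\mu_{k+1})\le T(\mu_k)$, so the upward closure of the $T(\mu_k)$ is a filter. By Theorem~\ref{T3} and Corollary~\ref{Crest}, it equals $\cP(X)$ for a unique restricted datum $X$. The triple $(X,Y,Y')$ does not change when we pass to a subsequence of the chain. Two chains with the same closure have subsequences which interleave into a single chain. So $(X,Y,Y')$ depends only on the closure.

\emph{The invariants determine the closure.} Let $\lambda$ be any $p$-regular partition of the form~\eqref{Eshape} with $T(\mu)\in\cP(X)$. For large $k$ we have $T(\mu_k)\le T(\mu)$. By Lemma~\ref{Ladj}a), there is $\sigma$ such that
\begin{equation}\label{Esigma}
T(\mu_k)\mid T(\mu)\otimes T(\sigma),\qquad T(\sigma)\mid T(\mu)^*\otimes T(\mu_k).
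\end{equation}
By the second relation, the entries of $\sigma$ lie between $(\mu_k)_m-\mu_1$ and $(\mu_k)_1-\mu_m$. By~\eqref{Egrow}, for large $k$ they lie between $0$ and $N_k-N$. So $T(\sigma)\mid(\Lambda^\cdot V_m)^{\otimes(N_k-N)}$ by (F3), and $L_N[\lambda]$ occurs in $L_{N_k}[\lambda_k]$ by~\eqref{Emid}. Hence the closure consists exactly of the simple modules occurring in these $L_N[\lambda]$. It therefore depends only on $(X,Y,Y')$, and it contains $\Phi(X,Y,Y')$.

\emph{Every triple occurs.} Let $X$ be restricted, of size $m$. By Corollary~\ref{Crest} and Lemma~\ref{Lreg}, there are $p$-regular weights $\mu_k\in\Omega(X)$ such that the $T(\mu_k)$ decrease and have upward closure $\cP(X)$. Twisting by determinants, we arrange that $(\mu_{k+1})_m>(\mu_k)_1$ and that the entries of $\mu_1$ exceed those of $Y$. Then we let $N_k$ grow fast enough. By the argument of the previous paragraph, the partitions~\eqref{Eshape} built from $N_k$ and $\mu_k$ form a chain. Its invariants are $(X,Y,Y')$. Its members lie in $\Phi(X,Y,Y')$, so its closure equals $\Phi(X,Y,Y')$.
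\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
We repeat the preceding proof, with~\eqref{Ebr2} in place of~\eqref{Ebr1} and with $s'=0$. A bounded chain is eventually of the form $\lambda_k=(\mu_k,Y)$ with $(\mu_k)_m\to\infty$. Here $m>0$, because $|\lambda_k|\to\infty$. Applying (F1) to the cocharacter $(0^m,(-1)^s)$ gives the analogue of~\eqref{Emid}:
$$D^{(\mu,Y)}\text{ occurs in }D^{(\mu',Y)}\iff T(\mu')\mid T(\mu)\otimes V_m^{\otimes(|\mu'|-|\mu|)}.$$
As before, we obtain invariants $(X,Y)$ of the closure, with $X$ restricted and nonempty.

Only the step following~\eqref{Esigma} changes. The weight $\sigma$ has nonnegative entries for large $k$. It is $p$-regular by Lemma~\ref{Lreg}, since $T(\sigma)\le T(\mu_k)$. Hence $T(\sigma)\mid V_m^{\otimes|\sigma|}$ by (F4), and $D^{(\mu,Y)}$ occurs in $D^{\lambda_k}$. It follows as above that $(X,Y)$ determines the closure, that every pair occurs, and that the closure equals $\Phi(X,Y)$.
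\end{proof}

\end{document}
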